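\documentclass[a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\HH{\mathcal{H}}
\def\FF{\mathcal{F}}
\def\Ad{\mathop{\mathrm{Ad}}\nolimits}
\def\Ker{\mathop{\mathrm{Ker}}\nolimits}
\def\dist{\mathop{\mathrm{dist}}\nolimits}
\def\Im{\mathop{\mathrm{Im}}\nolimits}
\def\pr{\mathop{\mathrm{pr}}\nolimits}

\title[Horizontal curves in N\'eron models]{Horizontal curves in N\'eron models\\ and finiteness of normal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14D07, 14C30, 32G20.}
\keywords{N\'eron model; admissible normal function; intermediate Jacobian; height}

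\begin{document}
\maketitle
\begin{abstract}
The N\'eron model of a family of intermediate Jacobians over a curve is in general neither proper nor an analytic space.
We prove that its horizontal curves nevertheless satisfy a B\'ezout inequality and a genus bound in terms of degree and height, and that they are algebraic as soon as their height is finite.
We deduce that a variation of Hodge structure with no abelian part and no isotrivial part, over a base of any dimension, has only finitely many multivalued normal functions of bounded degree and height.
\end{abstract}

\section{Introduction}
Let $\HH$ be a polarized integral variation of Hodge structure (VHS) of weight $-1$ over a smooth connected quasi-projective variety $S$, and let $\pi:J\to S$ be its bundle of intermediate Jacobians.
If $\HH$ comes from a family of varieties, a homologically trivial cycle on the geometric generic fiber is defined over a finite extension of $\CC(S)$.
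It gives an admissible normal function (ANF) on a branched covering of $S$, that is, a {\it multivalued} ANF.
When $S$ is a curve, its values sweep out a {\it horizontal curve} $Z\subset J$.
Such a curve has a degree over $S$ and a height $h(Z)$, which generalizes the N\'eron-Tate height.

If the fibers of $J$ are abelian varieties, then $J$ has a projective model, and projective geometry gives the following:
\begin{itemize}
\item The number of common points of two curves is bounded by their degrees and heights;
\item The genus of a curve is bounded by its degree and height;
\item An analytic curve of finite area is algebraic.
\end{itemize}
In general $J$ is not algebraic, and N\'eron models were introduced as a substitute for the projective model.
Green, Griffiths and Kerr \cite{GGK} constructed one over a curve and proposed to do geometry on it.
Kato, Nakayama and Usui \cite{KNU1, KNU2} constructed one as a logarithmic manifold, and Hayama \cite{Hay} proved that these two are homeomorphic.
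Schnell \cite{Sch} gave a complex analytic version of the identity component over any base.

These models describe one normal function at a time.
For instance, a nonzero ANF on a curve has finitely many zeros, by Brosnan and Pearlstein \cite{BP1} and Saito \cite{Sa2}, and the zero locus is algebraic over any base \cite{BP2, KNU2, Sch}.
On a fixed covering of $S$, the ANFs form a finitely generated group modulo constants \cite{Sa1, Z}.
In a fixed algebraic family of coverings, those of bounded height are governed by the theorem of Cattani, Deligne and Kaplan \cite{CDK}.

However, the coverings of a given degree have unbounded genus and form infinitely many families, so these results give no control of all horizontal curves of given degree and height.
Nor is there an intersection theory on the N\'eron model to provide it.
We show that the three statements above hold for every VHS.
They come from one inequality.

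\begin{thm}[Theorems \ref{zeros} and \ref{curves}]\label{introA}
Let $S$ be a curve. There is a constant $c$, depending only on $\HH$, with the following properties.
\begin{enumerate}
\item A nonzero ANF $\nu$ on a connected covering of $S$ of degree $n$, with arbitrary branching, has at most $c\,(h(\nu)+n)$ zeros.
\item Two distinct horizontal curves of degrees $n_1,n_2$ and heights $h_1,h_2$ meet in at most $c\,(n_1h_2+n_2h_1+n_1n_2)$ points.
\item A horizontal analytic curve of degree $n$ and finite height $h$ is the image of an ANF on an algebraic curve of genus at most $c\,n(h+n)$.
\end{enumerate}
\end{thm}

These bounds have the same form as those on an elliptic surface.
On an elliptic surface, however, curves move in linear systems.
Outside the abelian part of $J$ they are rigid, and we obtain a finiteness theorem like Northcott's theorem over number fields.

\begin{thm}[Theorem \ref{main}]\label{introB}
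Let $S$ have any positive dimension, and assume the following.
\begin{enumerate}[\rm (a)]
\item Some fiber of $\HH$ has no nonzero rational Hodge substructure of type $\{(-1,0),(0,-1)\}$.
\item No nonzero vector of $\HH_\QQ$ has a finite monodromy orbit.
\end{enumerate}
Then for all $n$ and $h$ there are only finitely many multivalued ANFs of degree at most $n$ and height at most $h$.
\end{thm}

For example, the homologically trivial $1$-cycles on the generic quintic threefold that are defined over extensions of bounded degree and have bounded height take finitely many Abel-Jacobi values, although the whole Abel-Jacobi image has infinite rank \cite{Cl}.
Kato \cite[\S 2.1]{K} conjectures finiteness for mixed motives of bounded height with fixed graded quotients over a fixed number field.
Theorem \ref{introB} is a Hodge-theoretic analogue in which the field of definition is allowed to vary.
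The Northcott property of Gao and Zhang \cite{GZ} is of another kind: it concerns the specializations of one family of cycles.
In our theorems $\HH$ is fixed.
We do not prove that $c$ stays bounded when the base curve degenerates inside a larger base.

We outline the proof.
Around each zero, a normal function has a definite amount of area at the scale of the shortest period.
At a puncture of $S$ the periods shrink, at rates given by the monodromy weight filtration, and this area tends to $0$.
We recover the loss by passing through the weight filtration one step at a time.
Lemma \ref{transverse} shows that the shrinking directions are transverse to the horizontal ones, except for a subspace which behaves like the multiplicative part of a classical N\'eron model.
In the transverse directions we use a variant of Lelong's monotonicity formula (Proposition \ref{descent}).
In the multiplicative directions we use a smoothing of the corner of N\'eron's local height on a Tate curve (Proposition \ref{toric}).
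All these estimates follow from Stokes' theorem, so the genus of the covering does not enter.

\section{Preliminary}
In this section, we define heights and state the known results that we use.
The local system $\HH_\ZZ$ is assumed to be torsion free.
We write $\nabla$ for the flat connection, $\FF$ for the Hodge filtration, $Q$ for the polarization and $|\cdot|$ for the Hodge norm.
Pullbacks of $\HH$ are also denoted by $\HH$.

\subsection{Horizontal maps and heights}
The fiber of $J$ over $s$ is
$$J_s=F^0_s\backslash H_{\CC,s}/H_{\ZZ,s}\cong H_{\RR,s}/H_{\ZZ,s}.$$
We call $E_s:=H_{\RR,s}\cap F_s^{-1}$ the {\it horizontal subspace}.
Its complexification is $H_s^{-1,0}\oplus H_s^{0,-1}$.
We give it the complex structure $I$ which acts as $i$ on $H_s^{-1,0}$, and we choose the sign of $Q$ so that $Q(e,Ie)=|e|^2$ for $e\in E_s$.

Let $\nu:X\to J$ be a holomorphic map from a complex manifold, and put $f=\pi\circ\nu$.
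We say that $\nu$ is {\it horizontal} if its local holomorphic liftings $\tilde\nu$ to $\HH$ satisfy $\nabla\tilde\nu\in\FF^{-1}\otimes\Omega^1_X$.
Locally $\nu$ also has a smooth real lifting $u$, unique modulo $\HH_\ZZ$.
The $1$-form $\nabla u$ is therefore defined on all of $X$.

\begin{lem}\label{linear}
If $\nu$ is horizontal, then $\nabla u$ is a complex linear map $TX\to f^*E$.
\end{lem}
\begin{proof}
The difference $u-\tilde\nu$ is a smooth section of $\FF^0$.
Hence $\nabla u$ has values in $\FF^{-1}$, and its $(0,1)$-part has values in $\FF^0$.
Since $\nabla u$ is real, it has values in $E$, and its $(0,1)$-part has values in $H^{0,-1}$.
\end{proof}

We set $\beta=\beta_\nu:=\frac12Q(\nabla u\wedge\nabla u)$.
By Lemma \ref{linear}, this is a semipositive $(1,1)$-form.
It is known as the Betti form.

On a Riemann surface with local coordinate $t_1+it_2$, we write
$$|\gamma|^2:=\tfrac12\left(|\gamma_1|^2+|\gamma_2|^2\right)dt_1\wedge dt_2$$
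for a vector-valued form $\gamma=\gamma_1dt_1+\gamma_2dt_2$.
Thus $\beta=|\nabla u|^2$.
Inequalities between forms and their norms are meant pointwise in a local coordinate.
For a function $\psi$ with $d\psi=\psi_1dt_1+\psi_2dt_2$, we put $d^c\psi=\psi_1dt_2-\psi_2dt_1$.

\begin{dfn}
The {\it height} of a horizontal map $\nu:\Gamma\to J$ from a Riemann surface is
$$h(\nu):=\int_\Gamma\beta_\nu\in[0,\infty].$$
When $S$ is a curve, a {\it horizontal curve} is an irreducible closed analytic curve $Z\subset J$, not contained in a fiber, whose normalization $\nu:\Gamma\to J$ is horizontal.
Since $\pi$ is proper, $\Gamma\to S$ is a branched covering of finite degree.
We call this the {\it degree} of $Z$, and we put $h(Z):=h(\nu)$.
\end{dfn}
The height is not divided by the degree.
The definition allows $\Gamma\to S$ to have infinitely many branch points.

\subsection{Admissible normal functions}
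Let $X$ be a smooth connected algebraic variety with a morphism $f:X\to S$.
An ANF on $X$ is a horizontal lifting $\nu:X\to J$ of $f$ whose associated variation of mixed Hodge structure is admissible \cite{Sa1}.
The ANFs form a group and are stable under algebraic pullback.
A horizontal lifting is admissible if a positive multiple of it is.
On a curve, an ANF extends to a section of the N\'eron model across each puncture with unipotent monodromy \cite{GGK}.
In particular, it extends holomorphically across a point at which $\HH$ does not degenerate.

The monodromy of the liftings of $\nu$ defines a class $[\nu]\in H^1(X,\HH_\ZZ)$.
Up to sign, its image in real cohomology is represented by $\nabla u$.
By a {\it Hodge class} we mean a rational class of type $(0,0)$, for the mixed Hodge structure on $H^1(X,\HH_\QQ)$ given by \cite{Sa3}.

\begin{thm}[\cite{Sa1}; see also \cite{BFNP}]\label{saito}
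The class of an ANF is a Hodge class, and every Hodge class in $H^1(X,\HH_\QQ)$ has a positive multiple which is the class of an ANF.
The ANFs with $[\nu]=0$ in $H^1(X,\HH_\ZZ)$ are exactly the images of the global flat sections of $\HH_\RR$.
\end{thm}

\begin{thm}[\cite{Z}]\label{zucker}
Let $X$ be a curve with smooth completion $j:X\hookrightarrow\bar X$.
The lowest weight part of $H^1(X,\HH_\QQ)$ is $H^1(\bar X,j_*\HH_\QQ)$, which is pure of weight $0$.
Together with its Hodge filtration, it is computed by the forms which are $L^2$ for the Poincar\'e and Hodge metrics.
Up to sign, it is polarized by the cup product $\langle\gamma,\gamma'\rangle=\int_XQ(\gamma\wedge\gamma')$.
\end{thm}

Suppose that $\nu$ is a horizontal lifting on such a curve and that $h(\nu)<\infty$.
Then $\nabla u$ is a closed $L^2$ form.
By Lemma \ref{linear}, it lies in $F^0$ of the complex of forms.
Hence
\begin{align}\label{square}
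[\nu]\text{ is a Hodge class, and }\ \langle[\nu],[\nu]\rangle=2h(\nu).
\end{align}

\begin{thm}[Lear; see {\cite[\S 6]{Ha}}, {\cite[Theorem 5.19]{P}}]\label{lear}
An ANF on an algebraic curve has finite height.
\end{thm}
Indeed, $2\beta_\nu$ is the curvature of the biextension line bundle, and the cited results extend a power of this bundle to $\bar X$ with a continuous metric.

\begin{thm}[\cite{CDK}]\label{cdk}
Consider a polarized integral VHS of weight $0$ on a smooth algebraic variety $B$, and fix $h>0$.
The pairs $(b,\gamma)$, where $\gamma$ is an integral Hodge class over $b\in B$ with $|\langle\gamma,\gamma\rangle|\leq h$, form an algebraic variety which is finite over $B$.
\end{thm}

\subsection{Multivalued normal functions}
Let $d=\dim S\geq 1$.
We fix a locally closed embedding of $S$ in a projective space, with Fubini-Study form $\omega_{\mathrm{FS}}$.

\begin{dfn}
A {\it multivalued ANF} is an ANF $\nu$ on a connected variety $U$ with an \'etale morphism $f:U\to S$.
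Two of them are identified if they agree on some connected component of $U_1\times_SU_2$.
It has {\it degree at most $n$ and height at most $h$} if it has a representative with
$$\deg f\leq n,\qquad \int_U\beta_\nu\wedge f^*\omega_{\mathrm{FS}}^{d-1}\leq h.$$
\end{dfn}

\begin{exm}[Classical case]
On an elliptic surface $y^2=x^3+a(s)x+b(s)$, the curves $x=\mathrm{const}$ give infinitely many multivalued ANFs of degree at most $2$ and bounded height.
If (b) of Theorem \ref{introB} fails, the flat sections of $\HH_\RR$ on a finite covering give infinitely many of height $0$.
So neither hypothesis can be omitted.
\end{exm}

\begin{exm}[Nonclassical case]
Suppose that the monodromy group is infinite, that it acts irreducibly on $\HH_\QQ$, and that $\FF^1\neq0$.
Then (b) holds.
If (a) failed, Baire's theorem would give a nonzero sub-VHS of type $\{(-1,0),(0,-1)\}$, so (a) holds too.
This applies to $H^3$, twisted to weight $-1$, of the universal quintic threefold and of the mirror quintic family.
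\end{exm}

\section{The horizontal subspace near a puncture}\label{sec-frame}
In this section, $S$ is a curve and we fix a puncture with unipotent monodromy $e^N$.
Let $q=e^{2\pi iz}$ be a local coordinate, where $z=x+iy$.
We work on the punctured disk $\{y>y_0\}$, where $y_0\geq2$ is large and depends only on $\HH$.
The symbols $\lesssim$, $\asymp$, $O(\cdot)$ and $C$ refer to constants which depend only on $\HH$ and on choices made from it.
They never depend on a covering of $S$ or on a horizontal map.

\subsection{A frame}
Let $\Phi(z)$ be the lifted period map on a fixed space $H_\CC$, so that $\Phi(z+1)=e^N\Phi(z)$.
Let $W$ be the weight filtration of $N$, {\it centered at $0$}.
By Schmid \cite{Sc}, $e^{-zN}\Phi(z)$ extends holomorphically over $q=0$, and its value there defines a mixed Hodge structure polarized by $N$.
By \cite[(2.20), (3.12)]{CKS}, this value is $e^{i\vartheta}\hat F$, where $\vartheta W_k\subset W_{k-2}$, the filtration $\hat F$ defines a polarized mixed Hodge structure split over $\RR$, and
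$$F_\sharp:=e^{iN}\hat F$$
is a Hodge structure of weight $-1$ polarized by $Q$.
Let $H_\CC=\bigoplus I^{p,q}$ be the Deligne decomposition of $\hat F$, so that $\overline{I^{p,q}}=I^{q,p}$.
Let $Y$ act on $I^{p,q}$ by $p+q+1$, and let $H_k\subset H_\RR$ be its eigenspace for $k$.
Then $W_k=\bigoplus_{l\leq k}H_l$, and $Y$ is an infinitesimal isometry of $Q$ which preserves $\hat F$.
For $w\in H_\RR$, we write $w_k$ and $w_{\geq k}$ for its components in $H_k$ and $\bigoplus_{l\geq k}H_l$.

As in \cite{Sc, CKS}, we use $y^{Y/2}e^{-xN}$ to trivialize $\HH_\RR$ smoothly over the punctured disk.
In this frame the lattice and the Hodge filtration are
$$\Lambda=y^{Y/2}e^{-xN}H_\ZZ,\qquad F(z)=y^{Y/2}e^{-xN}\Phi(z).$$
Write $e^{-zN}\Phi(z)=e^{A(q)}e^{i\vartheta}\hat F$ with $A$ holomorphic and $A(0)=0$.
Then
$$F(z)=e^{iN}\Ad(y^{Y/2})\big(e^{A(q)}e^{i\vartheta}\big)\hat F.$$
Hence $F(z)$ is at distance $O(1/y)$ from $F_\sharp$, and its derivative is $O(|dz|/y^2)$.
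In particular, the Hodge norm in this frame is comparable to a fixed norm.
Let $\Pi^p(z)$ and $\Pi_\sharp^p$ be the Hodge projections of $F(z)$ and $F_\sharp$.
The real operator $P(z):=\sum_p\Pi^p_\sharp\Pi^p(z)$ satisfies
\begin{align}\label{P}
P=1+O(1/y),\qquad dP=O(|dz|/y^2),
\end{align}
and it is an isomorphism of real Hodge structures from $F(z)$ to $F_\sharp$.

\subsection{The toric part}
From now on $E$ denotes the horizontal subspace of $F_\sharp$.
We set
$$T_-:=H_\RR\cap I^{-1,-1}\cap\Ker N\subset H_{-1},\qquad T_+:=\{e\in H_1\;|\;Ne\in T_-\},$$
and we call $T:=T_+\oplus T_-$ the {\it toric part}.
For a Tate curve $T=H_\RR$, whereas $T=0$ at the point of maximal unipotent monodromy of the mirror quintic family.
Let $T'$ be the $Q$-orthogonal complement of $T$, and put $E':=E\cap T'$.

\begin{lem}\label{transverse}
\begin{enumerate}
\item We have $H_\RR=T\oplus T'$, and both summands are stable under $N$ and $Y$.
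\item We have $E=T\oplus E'$ as complex vector spaces, and $Ie=Ne$ for $e\in T_+$.
\item We have $E\cap W_{-2}=0$ and $E'\cap W_{-1}=0$.
\end{enumerate}
\end{lem}
\begin{proof}
The map $N:H_1\to H_{-1}$ is an isomorphism of type $(-1,-1)$, so $T_+\subset I^{0,0}$.
Thus $T_\CC$ is contained in $\hat F^{-1}$ and is stable under $e^{iN}$, which gives $T\subset E$.
For $e\in T_+$, the vector $e+iNe=e^{iN}e$ lies in $F_\sharp^0\cap E_\CC$, where $I$ acts as $-i$.
Hence $Ie=Ne$, and $T$ is a real Hodge substructure of $F_\sharp$.
Since $Q$ polarizes $F_\sharp$, and $N$ and $Y$ are infinitesimal isometries preserving $T$, we obtain (1) and (2).

A real vector of $H_l\cap\hat F^{-1}$ lies in the sum of the $I^{p,q}$ with $p,q\geq-1$ and $p+q=l-1$.
This sum is $0$ for $l\leq-2$, and it is $I^{-1,-1}$ for $l=-1$.
If $w\in E$, every $Y$-component of $e^{-iN}w$ lies in $\hat F^{-1}$, and the highest one is the highest component of $w$, which is real.
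Hence $E\cap W_{-2}=0$.

Now let $w\in E\cap W_{-1}$.
Then $w_{-1}\in I^{-1,-1}$ and $w_{-3}-iNw_{-1}\in\hat F^{-1}$.
The $I^{-2,-2}$-component of the latter vector vanishes, and its imaginary part is $-Nw_{-1}$.
So $w_{-1}\in T_-$ and $w-w_{-1}\in E\cap W_{-2}=0$.
Therefore $E\cap W_{-1}=T_-$, which proves (3).
\end{proof}

We choose a basis $e_1,\dots,e_g$ of $T_+$ and a basis $e_{g+1},\dots,e_m$ of $H_1\cap T'$.
We fix a Euclidean norm on $H_\RR$ for which the $H_k$ are mutually orthogonal and the vectors $e_j,Ne_j$ are orthonormal.
Vectors in the frame are measured by this norm.

\subsection{Horizontal maps in the frame}
Let $\nu:\Gamma\to J$ be horizontal of finite height $h$, and suppose that $f=\pi\circ\nu$ is a branched covering of degree $n$.
Put $\Gamma_0:=f^{-1}\{y>y_0\}$.
We write $w=y^{Y/2}e^{-xN}u$ for a local real lifting in the frame.
Then $\nabla u$ becomes
\begin{align}\label{D}
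Dw=dw+Nw\,\frac{dx}{y}-Yw\,\frac{dy}{2y}.
\end{align}
By Lemma \ref{linear}, $\alpha:=P\,Dw$ is a complex linear $E$-valued form on $\Gamma_0$.
By (\ref{P}),
\begin{align}\label{alpha}
Dw=\alpha+O(|\alpha|/y),\qquad |\alpha|^2\asymp\beta.
\end{align}
We denote the $T$-component of $\alpha$ by $\alpha_T$.

If $\gamma\in H_\ZZ$ lies in $W_l\setminus W_{l-1}$, the $H_l$-component of $y^{Y/2}e^{-xN}\gamma$ is $y^{l/2}\gamma_l$.
Since $W$ is rational, $|\gamma_l|$ is bounded from below.
Hence there is $\delta>0$ such that, for every $k$, the nonzero elements of $\Lambda$ modulo $W_{k-1}$ have norm at least $10\delta y^{k/2}$.
We define subsets of $\Gamma_0$ by
$$U_k:=\{\dist(w,\Lambda+W_{k-1})<5\delta y^{k/2}\},\qquad V_k:=\{\dist(w,\Lambda+W_{k-1})\leq\delta y^{k/2}\}.$$
On $U_k$ we always choose the lifting with $|w_{\geq k}|<5\delta y^{k/2}$.
Then $w_{\geq k}$ is a well-defined smooth function on $U_k$.
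We have $U_k\subset U_{k+1}$ and $V_k\subset V_{k+1}$, and these functions are compatible.

\begin{dfn}
A nonnegative $2$-form $\mu$ on a subset of $\Gamma_0$ is {\it controlled} if $\int\mu\lesssim h+n$.
We extend such a form by zero to $\Gamma_0$.
\end{dfn}
For example, $\beta$ and $y^{-2}\log y\,|dz|^2$ are controlled.

\begin{lem}\label{stokes}
Let $\mu\geq0$ be a $2$-form on $\Gamma_0$ such that $\mu\lesssim\beta+|dz|^2$ where $y\leq2y_0$.
Suppose that there are a controlled form $\mu'$, a smooth $1$-form $\lambda$ and a smooth function $\psi$ on $\Gamma_0$ with
$$\mu\lesssim d\lambda+dd^c\psi+\mu',\qquad|\lambda|^2\lesssim|dz|^2+y\mu',\qquad|\psi|\lesssim y.$$
Then $\mu$ is controlled.
\end{lem}
\begin{proof}
Take a smooth function $0\leq\tau(y)\leq1$ with compact support in $(y_0,2R)$, equal to $1$ on $[2y_0,R]$, such that $|\tau'|\lesssim1/y$ and $|\tau''|\lesssim1/y^2$.
Since $f$ is proper, Stokes' theorem gives
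$$\int\tau\,(d\lambda+dd^c\psi)=\int(-d\tau\wedge\lambda+\psi\,dd^c\tau).$$
The integrand on the right is $O(|dz|^2/y+\mu')$.
It is supported where $y\in[y_0,2y_0]\cup[R,2R]$, and the integral of $|dz|^2/y$ over this set is $2n\log2$.
Thus $\int\tau\mu\lesssim h+n$, and we let $R\to\infty$.
\end{proof}
In each application below, the hypothesis for $y\leq 2y_0$ is immediate.

\section{An inequality}
In this section, we prove Theorem \ref{introA}.
The first two subsections keep the notation of section \ref{sec-frame}.

\subsection{The toric directions}
On $U_2$ we put $v:=y^{-1/2}w_{\geq2}$.
By (\ref{D}),
\begin{align}\label{dv}
dv=y^{-1/2}(Dw)_{\geq2}+(Y-1)v\,\frac{dy}{2y}-(Nv)_{\geq2}\,\frac{dx}{y}.
\end{align}

\begin{lem}\label{hardy}
The form $|v|^2|dz|^2/y$ is controlled on $\{|v|\leq3\delta\}\subset U_2$.
\end{lem}
\begin{proof}
Take a smooth nondecreasing function $\varphi$ with $\varphi'=1$ on $[0,9\delta^2]$ and $\varphi'=0$ on $[16\delta^2,\infty)$.
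The set $\{|v|\leq4\delta\}$ is closed in $\Gamma_0$, so $\varphi(|v|^2)$ extends by a constant to a smooth function on $\Gamma_0$.
Let $\lambda=-\varphi(|v|^2)\,dx$.
Since $\langle v,(Y-1)v\rangle\geq|v|^2$, (\ref{dv}) and (\ref{alpha}) give
$$d\lambda=2\varphi'\,dx\wedge\langle v,dv\rangle\geq\varphi'\left(\frac{|v|^2|dz|^2}{y}-C\frac{|v||dz|}{\sqrt y}|\alpha|\right)\geq\varphi'\,\frac{|v|^2|dz|^2}{2y}-C\beta.$$
Now apply Lemma \ref{stokes}.
\end{proof}

On $U_1$ we define functions $b_j$ and forms $\eta_j$ by
$$w_1=y^{1/2}\sum_{j=1}^mb_je_j,\qquad(Dw)_{-1}=y^{-1/2}\sum_{j=1}^m\eta_j\,Ne_j.$$
We put $\xi_j:=yb_j$ for $j\leq g$, and $\xi:=(\xi_1,\dots,\xi_g)$.
On a Tate curve, $\xi$ is a constant multiple of the logarithm of the absolute value of the multiplicative coordinate.

\begin{prop}\label{toric}
The form $\dfrac{y|\alpha_T|^2}{1+|\xi|^2}$ is controlled on $V_1$.
\end{prop}
\begin{proof}
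Writing locally $w_{-1}=y^{-1/2}\sum a_jNe_j$, we get $\eta_j=da_j+b_jdx$ from (\ref{D}).
Hence
\begin{align}\label{deta}
d\eta_j=db_j\wedge dx,\qquad|\eta_j|\lesssim\sqrt y\,|\alpha|.
\end{align}
The $H_1$-component of (\ref{D}) is
\begin{align}\label{db}
(Dw)_1=y^{1/2}\sum_jdb_j\,e_j+y^{-1/2}Nv_3\,dx,
\end{align}
and $Nv_3\in T'$ by Lemma \ref{transverse} (1).

Let $0\leq\chi(b,v)\leq1$ be a product of smooth cutoff functions of $b$ and of $v$, each equal to $1$ on the ball of radius $\delta$ and supported in the ball of radius $2\delta$.
Its support in $U_1$ is closed in $\Gamma_0$.
We define
$$G(t):=\int_0^t\arctan t'\,dt',\qquad\Psi_0(b,y):=\frac1y\sum_{j\leq g}G(yb_j),\qquad\Psi:=\chi\Psi_0,$$
and
$$\lambda:=\sum_{j=1}^m\frac{\partial\Psi}{\partial b_j}\,\eta_j-\Psi\,dx.$$
This form extends by zero to $\Gamma_0$.
By (\ref{deta}), the terms containing $db_j\wedge dx$ cancel in $d\lambda$, and we obtain
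\begin{align}\label{dlambda}
d\lambda=\sum_{j=1}^md\Big(\frac{\partial\Psi}{\partial b_j}\Big)\wedge\eta_j-\frac{\partial\Psi}{\partial v}\,dv\wedge dx-\frac{\partial\Psi}{\partial y}\,dy\wedge dx.
\end{align}

We estimate these terms on the support of $\chi$.
There the form
$$\mu':=\beta+\frac{|v|^2|dz|^2}{y}+\frac{\log y}{y^2}|dz|^2$$
is controlled, by Lemma \ref{hardy}.
By (\ref{dv}) and (\ref{db}), we have $|db|^2+|dv|^2\lesssim\mu'/y$.
Moreover, $\Psi_0$ is bounded, and
$$\frac{\partial\Psi_0}{\partial b_j}=\begin{cases}\arctan\xi_j&\text{if }j\leq g,\\0&\text{if }j>g,\end{cases}\qquad\frac{\partial\Psi_0}{\partial y}=\frac1{2y^2}\sum_{j\leq g}\log(1+\xi_j^2)\lesssim\frac{\log y}{y^2}.$$
Since $\partial\chi/\partial v$ vanishes for $|v|\leq\delta$, we also have $\partial\Psi/\partial v=O(|v|)$.
Therefore the last two terms of (\ref{dlambda}) are $O(\mu')$.
In the first term,
$$d\Big(\frac{\partial\Psi}{\partial b_j}\Big)=\chi\,d\Big(\frac{\partial\Psi_0}{\partial b_j}\Big)+O\Big(|db|+|dv|+\frac{\log y}{y^2}|dz|\Big),$$
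and the product of the error with $\eta_j$ is $O(\mu')$.
Hence
\begin{align}\label{dlambda2}
d\lambda=\chi\sum_{j\leq g}\frac{d\xi_j\wedge\eta_j}{1+\xi_j^2}+O(\mu').
\end{align}

Write $\alpha_T=\sum_{j\leq g}(\alpha_j'e_j+\alpha_j''Ne_j)$.
By Lemma \ref{transverse} (2), $\alpha_j:=\alpha'_j+i\alpha''_j$ has type $(1,0)$, so $\alpha_j'\wedge\alpha_j''=|\alpha_j|^2$.
By (\ref{alpha}) and (\ref{db}), for $j\leq g$ we have
$$d\xi_j=\sqrt y\,\alpha_j'+O\Big(\frac{|\alpha|}{\sqrt y}+\frac{|\xi_j||dz|}{y}\Big),\qquad\eta_j=\sqrt y\,\alpha_j''+O\Big(\frac{|\alpha|}{\sqrt y}\Big).$$
It follows that
$$d\xi_j\wedge\eta_j\geq\frac y2|\alpha_j|^2-C\Big(\beta+\frac{\xi_j^2|dz|^2}{y^2}\Big).$$
Substituting this in (\ref{dlambda2}), we get
$$d\lambda\geq\chi\,\frac{y|\alpha_T|^2}{2(1+|\xi|^2)}-C\mu'.$$
Finally, $\chi=1$ on $V_1$ and $|\lambda|^2\lesssim|dz|^2+y\beta$.
Lemma \ref{stokes} completes the proof.
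\end{proof}

\subsection{Descent along the weight filtration}
We fix a smooth function $0\leq\phi\leq1$ on $\RR$ with $\phi=1$ on $(-\infty,-1]$ and $\phi=0$ on $[0,\infty)$, and we put $\Theta(\ell):=-\int_\ell^\infty\phi$.

\begin{prop}\label{descent}
For each $k\leq0$, the form $y^{-k}\beta$ is controlled on $V_k$.
\end{prop}
\begin{proof}
This is clear for $k=0$.
Let $k\leq-1$, and assume the statement for $k+1$.
We put $E^\circ=E'$ if $k=-1$, and $E^\circ=E$ if $k\leq-2$.
Let $\alpha^\circ$ be the $E^\circ$-component of $\alpha$.
It is complex linear, and $\alpha-\alpha^\circ$ equals $\alpha_T$ or $0$ respectively.

Let $\pr$ be the projection onto $\bigoplus_{l>k}H_l$.
By Lemma \ref{transverse} (3), it is injective on $E^\circ$.
Choose a complement $M$ of $\pr(E^\circ)$.
By (\ref{P}), on $U_{k+1}$ we may write uniquely
$$w_{\geq k+1}=\pr(P^{-1}p)+p',\qquad p\in E^\circ,\quad p'\in M,$$
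with $|p|+|p'|\asymp|w_{\geq k+1}|$.
Since $W_k$ is stable under $N$ and $Y$, (\ref{D}) gives
$$dw_{\geq k+1}=\pr(P^{-1}\alpha)+O(|w_{\geq k+1}||dz|/y).$$
Hence
\begin{align}\label{dp}
(dp,dp')=(\alpha^\circ,0)+O\big(|w_{\geq k+1}||dz|/y+|\alpha-\alpha^\circ|\big).
\end{align}
We give $\CC\oplus E^\circ$ a Hermitian metric, antilinear in the first variable, for which the two summands are orthogonal.
We set
$$\sigma:=(y^k+|p'|^2)^{1/2},\qquad\zeta:=(\sigma,p)\in\CC\oplus E^\circ,\qquad r:=|\zeta|.$$
Then $r^2\asymp y^k+|w_{\geq k+1}|^2$.
By (\ref{dp}),
\begin{align}\label{dzeta}
d\zeta=(0,\alpha^\circ)+O(r\epsilon),\qquad\text{where }\ \epsilon:=\frac{|dz|}{y}+\frac{|\alpha-\alpha^\circ|}{r}.
\end{align}
The form $\epsilon^2$ is controlled on $V_{k+1}$.
For $k\leq-2$ this is clear.
For $k=-1$ we have $r^2\gtrsim(1+|\xi|^2)/y$ and $V_0\subset V_1$, so it follows from Proposition \ref{toric}.

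Consider $\theta:=r^{-2}\Im\langle\zeta,d\zeta\rangle$.
Its differential is the pullback of a Fubini-Study form.
Namely, if $d\zeta=\zeta_1dt_1+\zeta_2dt_2$ and $\perp$ denotes the projection orthogonal to $\CC\zeta$, then
$$d\theta=2r^{-2}\Im\langle\zeta_1^\perp,\zeta_2^\perp\rangle\,dt_1\wedge dt_2.$$
By (\ref{dzeta}), $\zeta_2=i\zeta_1+O(r\epsilon)$.
For $a\in E^\circ$, we have
$$|(0,a)^\perp|^2=|a|^2-r^{-2}|\langle p,a\rangle|^2\geq\sigma^2r^{-2}|a|^2.$$
Therefore
\begin{align}\label{theta}
d\theta\geq C^{-1}\frac{\sigma^2|\alpha^\circ|^2}{r^4}-C\epsilon^2,\qquad\theta=d^c\log r+O(\epsilon).
\end{align}

Now let $\ell:=\log\big(r/(\delta'y^{(k+1)/2})\big)$, where $\delta'>0$ is so small that $\{\ell\leq0\}\subset V_{k+1}$.
On $V_k$ we have $\sigma\asymp r\asymp y^{k/2}$, and so $\ell\leq-1$ there if $y_0$ is large.
We put
$$\psi:=\Theta(\ell),\qquad\lambda:=\phi(\ell)\theta-d^c\psi,$$
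and extend both by zero to $\Gamma_0$.
Since $r\geq y^{k/2}$, we have $|\psi|\lesssim\log y$.
By (\ref{theta}), $|\lambda|\lesssim\epsilon$.
Moreover,
$$d\lambda+dd^c\psi=\phi(\ell)\,d\theta+\phi'(\ell)\,d\ell\wedge\theta.$$
Both $d\ell$ and $\theta$ are $O(|\alpha|/r+\epsilon)$, and $r^2\asymp y^{k+1}$ where $\phi'(\ell)\neq0$.
So the last term is $O(y^{-k-1}\beta+\epsilon^2)$, and it is supported in $V_{k+1}$.
This bound is controlled by the induction hypothesis.
By (\ref{theta}) and Lemma \ref{stokes}, $y^{-k}|\alpha^\circ|^2$ is controlled on $V_k$.

This finishes the proof for $k\leq-2$.
For $k=-1$, we have $|\xi|\leq\delta$ on $V_{-1}$, so the remaining part $y|\alpha_T|^2$ is controlled by Proposition \ref{toric}.
\end{proof}

\subsection{The number of zeros}
\begin{thm}\label{zeros}
Let $S$ be a curve.
There is a constant $c$, depending only on $\HH$, with the following property.
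Let $\nu:\Gamma\to J$ be a horizontal map from a Riemann surface such that $f=\pi\circ\nu$ is a branched covering of degree $n$.
If $\nu$ does not vanish identically on any component of $\Gamma$, then it has at most $c\,(h(\nu)+n)$ zeros, counted with multiplicity.
\end{thm}
\begin{proof}
We may assume that $h=h(\nu)$ is finite.
Pulling back by a finite \'etale covering of $S$ multiplies the height and the number of zeros by the same factor, and it does not change the degree over the base.
So we may assume that all local monodromies are unipotent.

At each puncture, choose $\kappa\geq0$ with $W_{-\kappa-1}=0$.
Let $\omega$ be a smooth positive $2$-form on $S$ which equals $|dz|^2/y^2$ near the punctures.
Let $\rho$ be a smooth positive function on $S$ which is a constant multiple of $y^{-\kappa/2}$ on each disk $\{y>y_0\}$.
Let $\Omega\subset\Gamma$ be the set where $\nu$ has a real lifting $u$ of Hodge norm $|u|\leq\rho$.
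After multiplying $\rho$ by a small constant, every nonzero vector of $\HH_\ZZ$ has Hodge norm greater than $4\rho$, and $\Omega\cap\Gamma_0\subset V_{-\kappa}$ at each puncture.
Outside the disks $\rho^{-1}$ is bounded.
So Proposition \ref{descent} gives
\begin{align}\label{density}
\int_\Omega\rho^{-2}\beta\lesssim h+n.
\end{align}

Near $\Omega$, the image of $u$ in $\HH/\FF^0$ is a holomorphic section of norm $|u|/\sqrt2$, and its zeros are those of $\nu$.
By the distance decreasing property of period maps \cite{Sc}, the squared norm of the Higgs field of $\HH$ is $O(\omega)$.
This bounds the curvature of $\HH/\FF^0$, and also the square of the derivative of the Hodge metric with respect to $\nabla$.
In addition, $dd^c\log\rho$ and $|d\log\rho|^2$ are $O(\omega)$.
Hence $\ell:=\log(|u|/\rho)$ satisfies
$$dd^c\ell\geq2\pi\,\mathcal Z-Cf^*\omega,\qquad|d\ell|^2\lesssim|u|^{-2}\beta+f^*\omega,$$
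where $\mathcal Z$ is the counting measure of the zeros with multiplicity.
Let $\psi:=\Theta(\ell)\leq0$, extended by zero to $\Gamma$.
Then
$$dd^c\psi+\mu\geq2\pi\,\mathcal Z,\qquad\text{where }\ \mu:=C\left(f^*\omega+\mathbf 1_\Omega\,\rho^{-2}\beta\right).$$
By (\ref{density}), $\int\mu\lesssim h+n$.

For $a>0$, put $\psi_a:=\max(\psi,-a)$.
Then $dd^c\psi_a+\mu$ is a positive measure.
Let $\tau_R$ be a cutoff function on $S$ which passes from $1$ to $0$ in the range $R\leq y\leq2R$ at each puncture, with $dd^c\tau_R=O(R^{-2}|dz|^2)$.
Then
$$\int_\Gamma\tau_R\,dd^c\psi_a=\int_\Gamma\psi_a\,dd^c\tau_R=O(an/R).$$
Letting $R\to\infty$, we see that $dd^c\psi_a+\mu$ has total mass $\int\mu$.
As $a\to\infty$, these measures converge weakly to $dd^c\psi+\mu$.
Therefore $2\pi\,\mathcal Z(\Gamma)\leq\int\mu\lesssim h+n$.
\end{proof}

\subsection{Horizontal curves}
We apply Theorem \ref{zeros} to differences of branches, as one does to bound the discriminant of an algebraic point by its height.

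\begin{thm}\label{curves}
Let $S$ be a curve. After enlarging $c$, the following hold.
\begin{enumerate}
\item If $Z_1\neq Z_2$ are horizontal curves of degrees $n_1,n_2$ and heights $h_1,h_2$, then
$$\#(Z_1\cap Z_2)\leq c\,(n_1h_2+n_2h_1+n_1n_2).$$
\item Let $\nu:\Gamma\to J$ be the normalization of a horizontal curve of degree $n$ and height $h$.
Then $h$ is finite if and only if $\Gamma\to S$ is a finite morphism of algebraic curves and $\nu$ is an ANF.
In this case the genus of $\Gamma$ is at most $c\,n(h+n)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\nu_i:\Gamma_i\to J$ be the normalization of $Z_i$.
The normalization of $\Gamma_1\times_S\Gamma_2$ has degree $n_1n_2$ over $S$, and it carries the horizontal map $\nu_1-\nu_2$.
Since $\beta=|\nabla u|^2$, we have
$$h(\nu_1-\nu_2)\leq2n_2h_1+2n_1h_2.$$
Every component surjects onto $\Gamma_1$ and $\Gamma_2$.
As $Z_1\neq Z_2$, the difference does not vanish identically on any of them.
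Now (1) follows from Theorem \ref{zeros}.

In (2), the ``if" part is Theorem \ref{lear}.
Suppose that $h$ is finite.
We apply the same argument to the normalization of $\Gamma\times_S\Gamma$ with the diagonal component removed.
The difference of the two pullbacks of $\nu$ does not vanish identically on any remaining component, because $\nu$ is injective outside a discrete set.
A point $p\in\Gamma$ of ramification index $e_p$ gives $e_p-1$ branches of $\Gamma\times_S\Gamma$ through $(p,p)$ other than the diagonal, and the difference has a zero on each.
Hence
$$\sum_{p\in\Gamma}(e_p-1)\lesssim n(h+n).$$
So $\Gamma\to S$ has finitely many branch points, and it is algebraic by Riemann's existence theorem.
The Riemann-Hurwitz formula gives the bound on the genus.

By (\ref{square}), $[\nu]$ is a Hodge class.
By Theorem \ref{saito}, there are an integer $a\geq1$ and an ANF $\nu'$ with $[a\nu-\nu']=0$ in $H^1(\Gamma,\HH_\ZZ)$.
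The height of $a\nu-\nu'$ is finite by Theorem \ref{lear}, so it is zero by (\ref{square}).
Thus $a\nu-\nu'$ has a global real lifting, and this lifting is flat.
It follows that $a\nu-\nu'$ is admissible, and hence so is $\nu$.
\end{proof}

In particular, once the local monodromies are made unipotent, every horizontal map of finite height on a branched covering of $S$ factors through an algebraic curve, on whose completion it extends to a section of the N\'eron model.

\section{A finiteness theorem}
In this section, $S$ has any dimension $d\geq1$, and we prove the following theorem.

\begin{thm}\label{main}
Assume {\rm (a)} and {\rm (b)} of Theorem \ref{introB}.
For all $n$ and $h$, there are only finitely many multivalued ANFs of degree at most $n$ and height at most $h$.
\end{thm}

We first suppose that $S$ is a curve with infinitely many horizontal curves of bounded degree and height.
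The argument has four steps:
\begin{enumerate}
\item[Step 1.] Put infinitely many of the coverings in one algebraic family;
\item[Step 2.] Interpolate their normal functions by one ANF on the total space;
\item[Step 3.] Show that this ANF takes finitely many values in a general fiber of $J$; and
\item[Step 4.] Reduce a base of any dimension to a curve.
\end{enumerate}

\subsection{Proof of the finiteness theorem}
\subsubsection*{Setting:}
Let $S_{\mathrm{ab}}\subset S$ be the set of points $s$ such that $H_s$ has a nonzero rational Hodge substructure of type $\{(-1,0),(0,-1)\}$.
On the universal covering of $S$, a given nonzero rational subspace is such a substructure exactly when it is a complex subspace of $E_s$.
This defines a closed real analytic subset, which is not the whole space by (a).
Hence $S_{\mathrm{ab}}$ has measure zero.

In Steps 1--3, $S$ is a curve with smooth completion $\bar S$, and $Z_1,Z_2,\dots$ are distinct horizontal curves of degree at most $n$ and height at most $h$.
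Let $\nu_j:\Gamma_j\to J$ be their normalizations.
We will reach a contradiction, passing to subsequences freely.

\subsubsection*{Step 1:}
By Theorem \ref{curves}, the $\Gamma_j$ are algebraic curves of bounded genus and the $\nu_j$ are ANFs.
Thus the coverings $\bar\Gamma_j\to\bar S$ have bounded degree and a bounded number of branch points, so they are parametrized by finitely many Hurwitz spaces.
We may therefore find a smooth connected variety $B$, a smooth projective family of connected curves $\bar X\to B$, and a finite morphism $\bar X\to\bar S\times B$ over $B$ such that:
\begin{itemize}
\item The inverse image $X$ of $S\times B$ is the complement of a divisor which is \'etale over $B$;
\item Each $\Gamma_j$ is isomorphic over $S$ to a fiber $X_{b_j}$.
\end{itemize}
The map $\varpi:X\to B$ is a topological fiber bundle.

\subsubsection*{Step 2:}
The spaces $H^1(\bar X_b,j_*\HH_\QQ)$ form a polarized VHS of weight $0$ on $B$ \cite{Sa3, Z}.
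We use the lattice of classes which come from $H^1(X_b,\HH_\ZZ)$.
By (\ref{square}), $[\nu_j]$ is an integral Hodge class over $b_j$ with $|\langle[\nu_j],[\nu_j]\rangle|\leq2h$.
By Theorem \ref{cdk}, the pairs $(b_j,[\nu_j])$ lie on one algebraic variety.
We replace $B$ by a smooth connected locally closed subvariety of it which contains these pairs for infinitely many $j$, and we pull back $X$.
Then there is a flat section $\gamma$ of $R^1\varpi_*\HH_\QQ$ with $\gamma(b_j)=[\nu_j]$ for all $j$.

The image of $\pi_1(X_b)$ has finite index in $\pi_1(S)$, so $\varpi_*\HH_\QQ=0$ by (b).
The Leray spectral sequence gives
$$H^1(X,\HH_\QQ)\cong H^0(B,R^1\varpi_*\HH_\QQ)\hookrightarrow H^1(X_{b_j},\HH_\QQ).$$
The composite is an injective morphism of mixed Hodge structures.
By strictness, $\gamma$ is a Hodge class on $X$.
By Theorem \ref{saito}, there is an ANF $\nu$ on $X$ whose rational class is $a\gamma$ for some integer $a\geq1$.

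The class of $\nu|_{X_{b_j}}-a\nu_j$ is torsion.
The groups $H^1(X_b,\HH_\ZZ)$ are finitely generated and mutually isomorphic.
So, after multiplying $\nu$ and $a$ by one positive integer, all these classes vanish.
Since $\HH_\RR$ has no nonzero flat section on $X_{b_j}$, Theorem \ref{saito} gives
\begin{align}\label{interpolate}
\nu|_{X_{b_j}}=a\nu_j\quad\text{for all }j.
\end{align}

\subsubsection*{Step 3:}
Choose $s\in S\setminus S_{\mathrm{ab}}$ such that the nonempty sets $Z_j\cap J_s$ are pairwise disjoint.
The latter condition excludes only countably many points.
Divide the fiber of $X\to S$ over $s$ into finitely many smooth connected locally closed subvarieties, and let $X'$ be one of them.

The restriction $\nu|_{X'}$ is an ANF for the constant VHS $H_s$.
Its class is a morphism of mixed Hodge structures $H_1(X',\QQ)\to H_{\QQ,s}$.
The only Hodge types in $H_1(X',\QQ)$ are $(-1,0)$, $(0,-1)$ and $(-1,-1)$.
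So the image is a Hodge substructure of type $\{(-1,0),(0,-1)\}$, and it is zero because $s\notin S_{\mathrm{ab}}$.
As $H^1(X',H_{\ZZ,s})$ is torsion free, the integral class also vanishes.
By Theorem \ref{saito}, $\nu|_{X'}$ is constant.

Thus $\nu$ takes finitely many values in $J_s$.
Multiplication by $a$ on $J_s$ has finite kernel, so (\ref{interpolate}) shows that all the sets $Z_j\cap J_s$ lie in one finite set.
This contradicts the choice of $s$.
Hence, under (a) and (b), a curve $S$ has only finitely many horizontal curves of bounded degree and height.

\subsubsection*{Step 4:}
Now let $d\geq1$ be arbitrary.
Suppose that there are infinitely many distinct multivalued ANFs of degree at most $n$ and height at most $h$.
Take a sequence of them, with representatives $\nu_j$ on $f_j:U_j\to S$ satisfying these bounds.
Let $S^\circ$ be the set of $s\in S\setminus S_{\mathrm{ab}}$ such that every $f_j$ is a finite covering over a neighborhood of $s$ and the sets $\nu_j(f_j^{-1}(s))$ are pairwise disjoint.
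For $j\neq j'$, the maps $\nu_j$ and $\nu_{j'}$ differ on every component of $U_j\times_SU_{j'}$.
So the complement of $S^\circ$ has measure zero.

Let $L$ range over the linear subspaces of codimension $d-1$ in the ambient projective space.
By the theorems of Bertini and Zariski-Lefschetz, for almost every $L$ the intersection $S_L:=S\cap L$ is a smooth connected curve and $\pi_1(S_L)\to\pi_1(S)$ is surjective.
For almost every $L$, it also meets $S^\circ$.
Then (a) and (b) hold on $S_L$.
By Crofton's formula,
$$\int\Big(\int_{f_j^{-1}(S_L)}\beta_{\nu_j}\Big)dL=\int_{U_j}\beta_{\nu_j}\wedge f_j^*\omega_{\mathrm{FS}}^{d-1}\leq h$$
for a suitably normalized invariant measure $dL$.
By Fatou's lemma, we may choose $L$ as above and a subsequence along which the inner integrals are bounded.

Take a component of $f_j^{-1}(S_L)$.
It is a Zariski open subset of a smooth curve which is finite over $S_L$.
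The ANF $\nu_j$ extends to this curve, because $\HH$ does not degenerate on $S_L$.
Its image is a horizontal curve $Z_j$ over $S_L$ of degree at most $n$ and bounded height.
For $s\in S_L\cap S^\circ$, we have $Z_j\cap J_s\subset\nu_j(f_j^{-1}(s))$, so the $Z_j$ are distinct.
This contradicts Step 3, and Theorem \ref{main} is proved.\qed

\begin{thebibliography}{KNU2}
\bibitem[BFNP]{BFNP} P.~Brosnan, H.~Fang, Z.~Nie and G.~Pearlstein, {\it Singularities of admissible normal functions}, Invent. Math. {\bf 177} (2009), 599--629.
\bibitem[BP1]{BP1} P.~Brosnan and G.~Pearlstein, {\it The zero locus of an admissible normal function}, Ann. of Math. {\bf 170} (2009), 883--897.
\bibitem[BP2]{BP2} P.~Brosnan and G.~Pearlstein, {\it On the algebraicity of the zero locus of an admissible normal function}, Compos. Math. {\bf 149} (2013), 1913--1962.
\bibitem[CDK]{CDK} E.~Cattani, P.~Deligne and A.~Kaplan, {\it On the locus of Hodge classes}, J. Amer. Math. Soc. {\bf 8} (1995), 483--506.
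\bibitem[CKS]{CKS} E.~Cattani, A.~Kaplan and W.~Schmid, {\it Degeneration of Hodge structures}, Ann. of Math. {\bf 123} (1986), 457--535.
\bibitem[Cl]{Cl} H.~Clemens, {\it Homological equivalence, modulo algebraic equivalence, is not finitely generated}, Publ. Math. IH\'ES {\bf 58} (1983), 19--38.
\bibitem[GZ]{GZ} Z.~Gao and S.-W.~Zhang, {\it Heights of Ceresa and Gross-Schoen cycles}, preprint, arXiv:2407.01304.
\bibitem[GGK]{GGK} M.~Green, P.~Griffiths and M.~Kerr, {\it N\'eron models and limits of Abel-Jacobi mappings}, Compos. Math. {\bf 146} (2010), 288--366.
\bibitem[Ha]{Ha} R.~Hain, {\it Normal functions and the geometry of moduli spaces of curves}, in Handbook of Moduli, Vol.~I, International Press, 2013, 527--578.
\bibitem[Hay]{Hay} T.~Hayama, {\it N\'eron models of Green-Griffiths-Kerr and log N\'eron models}, arXiv:0912.4334.
\bibitem[K]{K} K.~Kato, {\it Height functions for motives}, Selecta Math. {\bf 24} (2018), 403--472.
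\bibitem[KNU1]{KNU1} K.~Kato, C.~Nakayama and S.~Usui, {\it Log intermediate Jacobians}, Proc. Japan Acad. Ser. A {\bf 86} (2010), 73--78.
\bibitem[KNU2]{KNU2} K.~Kato, C.~Nakayama and S.~Usui, {\it Classifying spaces of degenerating mixed Hodge structures, III: Spaces of nilpotent orbits}, J. Algebraic Geom. {\bf 22} (2013), 671--772.
\bibitem[P]{P} G.~Pearlstein, {\it $\mathrm{SL}_2$-orbits and degenerations of mixed Hodge structure}, J. Differential Geom. {\bf 74} (2006), 1--67.
\bibitem[Sa1]{Sa1} M.~Saito, {\it Admissible normal functions}, J. Algebraic Geom. {\bf 5} (1996), 235--276.
\bibitem[Sa2]{Sa2} M.~Saito, {\it Hausdorff property of the N\'eron models of Green, Griffiths and Kerr}, arXiv:0803.2771.
\bibitem[Sa3]{Sa3} M.~Saito, {\it Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. {\bf 26} (1990), 221--333.
\bibitem[Sc]{Sc} W.~Schmid, {\it Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. {\bf 22} (1973), 211--319.
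\bibitem[Sch]{Sch} C.~Schnell, {\it Complex analytic N\'eron models for arbitrary families of intermediate Jacobians}, Invent. Math. {\bf 188} (2012), 1--81.
\bibitem[Z]{Z} S.~Zucker, {\it Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. {\bf 109} (1979), 415--476.
\end{thebibliography}

\end{document}
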